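\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\P{{\mathbb P}}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\Fbar{\overline{\F}_p}
\def\eps{\varepsilon}
\def\one{{\mathbf 1}}
\def\Res{\operatorname{Res}}
\def\Tr{\operatorname{Tr}}
\def\SL{\operatorname{SL}}
\def\PGL{\operatorname{PGL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title{Universality in the existence problem for tame branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which tuples $(e_1,\dots,e_r)$ are the ramification indices of a tame genus-$0$ cover of the generic $r$-marked line in characteristic $p$. Osserman gave numerical criteria when $r=3$ or all $e_i<p$. We prove that for every $p$ and every $r\geq 4$ the problem is universal: each finite Frobenius-stable subset of $M_{0,r}(\Fbar)$ is exactly the set of ramification configurations of the covers with some fixed indices. We also show that existence is NP-hard, is not recognized by any finite automaton, and, as $p$ varies, detects the supersingular primes of an elliptic curve. For polynomial covers we give a complete criterion, for all $r$ and all indices, by a product of matrices indexed by base-$p$ digits.
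\end{abstract}
\maketitle

\section{Introduction}

A branched cover of the complex projective line amounts to a tuple of permutations with trivial product, so the existence of covers with prescribed ramification is a combinatorial question. In characteristic $p$ the same is true for monodromy groups of order prime to $p$ \cite{sga1}, but for other tame covers there is no known substitute for the Riemann existence theorem. Existence then depends on the position of the branch points, so strongly that over $\Fbar$ the tame fundamental group of a marked line determines it up to Frobenius \cite{ta}. One therefore takes the branch points to be generic, in the hope that the answer will become combinatorial again.

The basic test case is that of genus-$0$ covers with one ramification point over each branch point. Osserman \cite{os1,os2} settled it when there are three branch points, and when all ramification indices are less than $p$. For four branch points, Bouw and Osserman \cite{b-o} counted the covers of degree $p$, and Bouw and Zapponi \cite{b-z} treated two further families. Wakabayashi \cite{wa} related three-point covers with large indices to dormant opers of higher level. In this paper we allow arbitrary indices. We find that as soon as there are four branch points, the answer is no longer combinatorial: the covers of the generic line encode arbitrary arithmetic conditions over finite fields.

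To state the results we need some terminology. Throughout, $p$ is any prime and $k$ is any algebraically closed field of characteristic $p$.

\begin{defn}
A {\bf type} of length $r\geq 3$ and degree $d$ is a tuple $e=(e_1,\dots,e_r)$ of positive integers prime to $p$, with $e_i\leq d$ and $\sum_i(e_i-1)=2d-2$. It is {\bf polynomial} if $e_r=d$.

A {\bf map of type $e$} is a morphism $f:\P^1\to\P^1$ of degree $d$ over $k$, together with distinct points $P_1,\dots,P_r$ at which $f$ has ramification indices $e_1,\dots,e_r$. We call $P=(P_i)$ its ramification points and $Q=(f(P_i))$ its branch points. It is a {\bf cover} if the $Q_i$ are distinct.
\end{defn}

By the Hurwitz formula, such a map is tame and unramified away from the $P_i$. We write $h_p(e)$ for the number of covers of type $e$ of the geometric generic $r$-marked line, up to automorphism of the source. We say that $e$ {\bf occurs} if there is a map of type $e$. By \cite[Thm.\ 3.1]{os2}, this is equivalent to $h_p(e)>0$.

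In characteristic $0$ every type occurs, and its covers form a single irreducible family \cite{l-o}. As a model of a numerical answer in characteristic $p$, we recall the three-point criterion, in an equivalent form.

\begin{thm}[{Osserman \cite[Thm.\ 2.4]{os2}}]\label{three}
A type $(e_1,e_2,e_3)$ occurs if and only if $\sum_i|e_i-qa_i|\geq q$ for every power $q>1$ of $p$ and every $a\in\Z^3$ with odd sum.
\end{thm}

Let $M_{0,r}$ be the moduli space of $r$ distinct ordered points on $\P^1$. The following is our main theorem.

\begin{thm}\label{main}
Let $r\geq4$, and let $\Lambda\subseteq M_{0,r}(\Fbar)$ be any finite set stable under Frobenius. There is a type $e$ of length $r$, independent of $k$ and with all $e_i\geq2$, having the following property. Given distinct $P_1,\dots,P_r$ and arbitrary $Q_1,\dots,Q_r$ in $\P^1(k)$, normalized so that $P_r=Q_r=\infty$, these conditions are equivalent:
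\begin{itemize}
\item[a)] there is a map of type $e$, necessarily unique, with ramification points $P$ and branch points $Q$;
\item[b)] $P$ defines a point of $\Lambda$, the $Q_i$ are distinct, and no polynomial of degree at most $r-3$ takes $P_i$ to $Q_i$ for all $i<r$.
\end{itemize}
In particular, taking ramification points gives a bijection from the covers of type $e$ of the generic $r$-marked line to $\Lambda$.

Moreover, no tame admissible cover of a singular stable $r$-marked curve of genus $0$ has type $e$.
\end{thm}

The covers of a given type are permuted by Frobenius, so the hypothesis that $\Lambda$ be stable is necessary. The theorem says that it is the only restriction on a finite set. The last assertion says that these covers cannot be built by smoothing, which answers negatively, for genus-$0$ covers, the question on good degenerations raised in \cite[\S 6]{os2}. The first covers of the generic line without good degeneration are due to Bouw \cite{bo1,bo2}.

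Conditions like those of Theorem \ref{three}, made of linear inequalities and congruences quantified over powers of $p$, define {\bf $p$-automatic} sets: membership is decided by a finite automaton reading the base-$p$ digits of the $e_i$ simultaneously \cite{bhmv}. Our second result shows that no such criterion exists beyond three points, and that unless $\mathrm{P}=\mathrm{NP}$ there is no efficient criterion of any kind.

\begin{thm}\label{hard}
Fix $p$ and $r\geq4$, and represent integers by their base-$p$ expansions.
\begin{itemize}
\item[(i)] The set of types of length $r$ which occur is not $p$-automatic.
\item[(ii)] It is NP-hard to decide whether a type of length $r$ occurs.
\item[(iii)] For $r=4$, it is $\#$P-hard to compute $h_p(e)$.
\end{itemize}
All three statements hold already for polynomial types.
\end{thm}

By contrast, in characteristic $0$ a polynomial type of length $4$ has exactly $d$ covers \cite[Thm.\ 4.2]{l-o}. The dependence on $p$ is also arithmetic.

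\begin{thm}\label{ss}
For $p\geq5$, put $M=p(p-1)/2$. The type
$$(M+p-2,\ M+3,\ M+2,\ 3M+p+1)$$
occurs in characteristic $p$ if and only if the elliptic curve $y^2=x(x-1)(x+2)$ has ordinary reduction at $p$. The primes for which it does not occur form an infinite set of density $0$.
\end{thm}

On the positive side, Theorem \ref{poly} below determines all maps of polynomial type, for any length and any indices.

The idea of the proofs is to treat the base-$p$ expansion of $e$ as a program. Appending digits to a type leaves the ramification points of its maps in place and transforms the branch points. Two kinds of digits suffice. The first performs a test, retaining only those $P$ which carry a map with certain coincident branch points. The second acts invertibly on the branch points. After one test has confined $P$ to a finite field, the invertible operations generate the action of $\SL_2$ over a product of finite fields, and this lets us choose the outcome of a later test independently on each Frobenius orbit.

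Both operations have precursors for a single factor of $p$, in Osserman's constructions \cite[Lem.\ 5.2, Prop.\ 5.4]{os1}. Bouw and Zapponi \cite[\S 4]{b-z} used the second of these to relate four-point covers to three-point maps, and found Hurwitz curves along whose components the ramification points are constant. What is new here is the exact description of such operations at every power of $p$, and the analysis of what they generate. Products of Frobenius-twisted matrices are familiar from Hasse--Witt invariants of cyclic covers \cite{bo1,ta}, and a related self-similarity in base-$p$ digits underlies the theory of syzygy gaps of Han, Monsky and Teixeira \cite{te}.

\section{Numerical results: the case of polynomials}\label{s-poly}

In this section we describe the effect of appending digits to a type, and deduce the criterion for polynomials. We start with a simple observation.

\begin{lem}\label{unique}
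A map of type $e$ is determined by $P$ and $Q$, and no $r-1$ of its branch points coincide.
\end{lem}

\begin{proof}
Suppose $A/B$ and $A'/B'$ are two such maps, written as quotients of binary forms of degree $d$. Then $AB'-A'B$ vanishes to order at least $e_i$ at $P_i$. Since $\sum_ie_i=2d-2+r>2d$, it is zero. If the $Q_i$ with $i\neq j$ coincided, their fiber would have length at least $2d-2+r-e_j>d$.
\end{proof}

\begin{notn}\label{notn}
Put $n=r-1$. When $P_r=\infty$, we omit it and regard $P$ as a vector in $k^n$ with distinct entries. We write $P^q=(P_i^q)_i$, $\one=(1,\dots,1)$, and $\eps_i$ for the $i$th standard basis vector. Let
$$Z(e,P)\subseteq k^n$$
be the set of $Q$ for which there is a map of type $e$ with ramification points $(P,\infty)$ and branch points $(Q,\infty)$.

For $a\in\Z_{\geq0}^n$, put $|a|=\sum_ia_i$, $[a]=(a_1,\dots,a_n,|a|)$, and $\Pi_a=\prod_i(x-P_i)^{a_i}$. Given $Q\in k^n$, let $H$ be the unique polynomial of degree less than $|a|+n$ with
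$$H\equiv Q_i \pmod{(x-P_i)^{a_i+1}}\qquad(1\leq i\leq n).$$
Divide it by $\Pi_a$, so that $H=\Pi_ah+F$ with $\deg F<|a|$ and $\deg h<n$. We define a linear endomorphism $N_a(P)$ of $k^n$ by
$$N_a(P)Q=(h(P_1),\dots,h(P_n)).$$
\end{notn}

The set $Z(e,P)$ is invariant under $Q\mapsto\alpha Q+\beta\one$ for $\alpha\neq0$, and contains no multiple of $\one$ by Lemma \ref{unique}. If $e$ is polynomial, then $Q_i\neq Q_r$ for all $i<r$, so these sets account for all maps of type $e$.

The map $N_a(P)$ preserves the line $k\one$. Applying the residue theorem to $H\,dx/((x-P_i)\Pi_a)$ gives its matrix entries:
$$N_a(P)_{ij}=\Res_{x=P_j}\frac{dx}{(x-P_i)\Pi_a(x)}.$$

The next lemma is our basic tool. It applies to all types, polynomial or not.

\begin{lem}\label{digit}
Let $e$ be a type of degree $d$, let $q$ be a power of $p$ larger than $e_1,\dots,e_n$, and let $a\in\Z_{\geq0}^n$. Then $e+q[a]$ is a type of degree $d+q|a|$, and
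$$Q\in Z(e+q[a],P)\iff N_a(P^q)Q\in Z(e,P).$$
\end{lem}

\begin{proof}
The first assertion is clear. Fix $Q$, and form $\Pi_a,H,h,F$ as in Notation \ref{notn} for the points $P^q$. Put $Q'_i=h(P_i^q)$. Consider the bijection $g\mapsto f$ of $k(x)$ given by
$$f=F(x^q)+\Pi_a(x^q)\,g=H(x^q)+\Pi_a(x^q)\bigl(g-h(x^q)\bigr).$$
At $P_i$, the function $\Pi_a(x^q)$ has order $qa_i$, while $H(x^q)-Q_i$ has order at least $qa_i+q$, and $h(x^q)-Q'_i$ has order at least $q$. Since $e_i<q$, the second formula shows that $f-Q_i$ has order exactly $e_i+qa_i$ at $P_i$ if and only if $g-Q'_i$ has order exactly $e_i$ there.

Since $\deg F<|a|$, the first formula shows that $f$ has a pole of order $e_r+q|a|$ at $\infty$ if and only if $g$ has a pole of order $e_r$. Away from $\infty$ and the $P_i$, the two functions have the same poles with the same orders. So when the preceding conditions hold, $\deg f=\deg g+q|a|$. Thus $f$ has type $e+q[a]$ and branch points $Q$ exactly when $g$ has type $e$ and branch points $Q'$.
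\end{proof}

\begin{thm}\label{poly}
Let $e$ be a polynomial type, and write
$$(e_1-1,\dots,e_n-1)=u_0+pu_1+\dots+p^mu_m,\qquad u_j\in\{0,\dots,p-1\}^n.$$
There is a polynomial of type $e$ with critical points $P$ and critical values $Q$ if and only if
$$N_{u_0}(P)\,N_{u_1}(P^p)\cdots N_{u_m}(P^{p^m})\,Q=\alpha P+\beta\one$$
for some $\alpha\in k^*$ and $\beta\in k$.
\end{thm}

\begin{proof}
Deleting $u_m$, for $m\geq1$, leaves a polynomial type whose first $n$ indices are at most $p^m$ and prime to $p$, hence less than $p^m$. By Lemma \ref{digit} and induction we may therefore assume $m=0$.

Put $a=u_0$, so that $d=|a|+1<|a|+n$. The required polynomial can only be the interpolating polynomial $H$. Conversely, suppose $\deg H=d$. As $p\nmid d$, the derivative $H'$ has degree $|a|$, and it is divisible by $\Pi_a$. So it vanishes to order exactly $a_i$ at $P_i$, and $H$ has type $e$. Finally, $\deg H=d$ means that $\deg h=1$, which is the stated condition.
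\end{proof}

We will need to evaluate $N_a(P)$ in a few cases, all covered by one lemma.

\begin{lem}\label{eval}
Let $C\subseteq\{1,\dots,n\}$ be nonempty and let $s$ be a power of $p$. Suppose that $a$ is supported on $C$, that all $a_j<s$, and that $|a|\geq(|C|-1)s$. Given $Q$, let $L$ be the polynomial of degree less than $|C|$ with $L(P_j^s)=Q_j$ for $j\in C$. Then, modulo $k\one$, the vector $N_a(P)Q$ has entries
$$0\quad(i\in C),\qquad \frac{Q_i-L(P_i^s)}{\Pi_a(P_i)}\quad(i\notin C).$$
\end{lem}

\begin{proof}
Put $W=\prod_{j\in C}(x-P_j)$. For any polynomial $w$, the polynomial $L(x^s)+\Pi_aWw$ satisfies the congruences defining $H$ at the $P_j$ with $j\in C$. We can choose $w$ of degree less than $n-|C|$ so that it takes the value $Q_i$ at each remaining $P_i$, and then it equals $H$. Since $L(x^s)$ has degree at most $|a|$, the quotient $h$ is $Ww$ plus a constant.
\end{proof}

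Taking $C=\{1\}$ and $s$ large, we find for any $b\geq0$ that
\begin{equation}\label{scale}
N_{b\eps_1}(P)\,\eps_1\equiv-\bigl(0,(P_2-P_1)^{-b},\dots,(P_n-P_1)^{-b}\bigr)\pmod{k\one}.
\end{equation}

For any $C$ and any power $s\geq|C|$ of $p$, let $a^C$ be the vector with entry $|C|-1$ at the least element of $C$, entry $s-1$ at the other elements of $C$, and $0$ elsewhere. It satisfies the hypotheses of the lemma. We call $t=a^{\{2,\dots,n\}}$ the {\bf test vector} for $s$. We also let $U(P)\subseteq k^n$ be the set of $Q$ such that no polynomial of degree at most $n-2$ takes $P$ to $Q$. It is the complement of the hyperplane
\begin{equation}\label{hyper}
\sum_i\frac{Q_i}{\prod_{j\neq i}(P_i-P_j)}=0.
\end{equation}

\begin{cor}\label{test}
Let $e$ and $q$ be as in Lemma \ref{digit}, and let $t$ be the test vector for $s$. Then
$$Z(e+q[t],P)=\begin{cases}U(P^{qs})&\text{if }\eps_1\in Z(e,P),\\ \emptyset&\text{otherwise.}\end{cases}$$
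\end{cor}

\begin{proof}
By Lemma \ref{eval}, $N_t(P^q)Q$ is a multiple of $\eps_1$ modulo $k\one$, and the multiple is nonzero exactly when $Q\in U(P^{qs})$. Now apply Lemma \ref{digit}.
\end{proof}

\section{Branch points and Frobenius}\label{s-moves}

We turn to the invertible operations. A {\bf move} at a pair of indices $i\neq j$ replaces a type $e$ of degree $d$ by the type $e+q(\eps_i+\eps_j)$ of degree $d+q$, where $q>d$ is a power of $p$.

\begin{lem}\label{move}
Let $e'$ be obtained from $e$ by this move. Every map of type $e'$ has $Q_i\neq Q_j$. If $P_i=0$ and $P_j=\infty$, then $g\mapsto x^qg$ is a bijection from the maps of type $e$ with ramification points $P$ and $(Q_i,Q_j)=(0,\infty)$ to the maps of type $e'$ with the same properties.
\end{lem}

\begin{proof}
The first statement holds because $e'_i+e'_j>d+q$. Multiplication by $x^q$ increases by $q$ the order of the zero at $0$ and of the pole at $\infty$, and changes no other zero or pole. In particular it increases the degree by $q$. At a point $P_l$ where $g$ is finite and nonzero, $x^qg-P_l^qg$ vanishes to order $q>e_l$. So $g$ has index $e_l$ there if and only if $x^qg$ does.
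\end{proof}

Moves therefore never create ramification configurations: if $P$ carries no map of type $e$, it carries none of type $e'$.

Now assume $r\geq4$, fix $m\geq2$ with $p^m\geq r$, and put
$$\F=\F_{p^m},\qquad S=M_{0,r}(\F).$$

\begin{cor}\label{separate}
Given $e$ and $i\neq j$, there is a type $e'$ obtained from $e$ by moves at $(i,j)$ with the following property. For $P\in S$, there is a map of type $e'$ with data $(P,Q)$ if and only if there is one of type $e$ and $Q_i\neq Q_j$.
\end{cor}

\begin{proof}
Perform $p^m-1$ moves, each with $q$ a power of $p^m$. Use coordinates as in Lemma \ref{move} in which the other $P_l$ lie in $\F^*$. Each move multiplies $Q_l$ by $P_l$, so their composite fixes $Q_l$.
\end{proof}

To control longer sequences of moves, we restrict attention to a one-parameter family of branch configurations which they preserve.

\begin{notn}
Let $I=(i_1,i_2,i_3)$ be three distinct indices, with complement $C$ in $\{1,\dots,r\}$. Let $Y_I\subseteq(\P^1)^r$ consist of those $Q$ such that the $Q_j$ for $j\in C$ are all equal to a single point, while the $Q_i$ for $i\in I$ differ from this point and are not all equal. Placing the common point at $\infty$, put
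$$\mu(Q)=\frac{Q_{i_3}-Q_{i_1}}{Q_{i_2}-Q_{i_1}}.$$
This identifies the set of $\PGL_2$-orbits in $Y_I$ with $\P^1$. Let $Z_I(e,P)\subseteq\P^1$ be the set of $\mu(Q)$, for $Q\in Y_I$ such that there is a map of type $e$ with data $(P,Q)$.

Let $R$ be the ring of functions $S\to\F$ which commute with Frobenius. It is the product, over the Frobenius orbits in $S$, of the fields of definition $\F_p(P)$.
\end{notn}

\begin{prop}\label{steer}
For any type $e$ and any $\gamma\in\SL_2(R)$, there is a type $e'$, obtained from $e$ by moves at pairs $(i,j)$ with $i\in I$ and $j\in C$, such that
$$Z_I(e',P)=\gamma(P)\,Z_I(e,P)\qquad\text{for all }P\in S.$$
\end{prop}

\begin{proof}
Fix $j\in C$. Choose the coordinate on the source with $(P_{i_1},P_{i_2},P_j)=(0,1,\infty)$, and let $\lambda_j$ be the coordinate of $P_{i_3}$. The $\lambda_j$ form a system of coordinates on $M_{0,r}$ over $\F_p$. By the Chinese remainder theorem they generate $R$, and $\lambda_j$ and $1-\lambda_j$ are units in $R$.

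Put $Q_j=\infty$. By Lemma \ref{move}, a move at $(i,j)$ acts on maps by $g\mapsto Q_i+(x-P_i)^q(g-Q_i)$, and so on branch points by
$$Q_l\mapsto Q_i+(P_l-P_i)^q(Q_l-Q_i).$$
This fixes the branch points at $\infty$ and permutes the configurations in $Y_I$. For $i=i_1$ and $i=i_2$, it acts on $\mu$ by $A_j^q$ and $B_j^q$ respectively, where
$$A_j(\mu)=\lambda_j\mu,\qquad B_j(\mu)=1+(1-\lambda_j)(\mu-1).$$

As affine maps over $R$, both $A_j$ and $B_j$ have order dividing $p^m-1$. We may choose $q>d$ congruent to any given power of $p$ modulo $p^m-1$. Writing exponents in base $p$, we thus obtain any integer power of $A_j$ or $B_j$ in at most $m(p-1)$ moves.

Now $B_jA_j(\mu)=\lambda_j(1-\lambda_j)\mu+\lambda_j$ and $A_jB_j(\mu)=\lambda_j(1-\lambda_j)\mu+\lambda_j^2$. Hence $B_jA_j(A_jB_j)^{-1}$ is translation by $\lambda_j(1-\lambda_j)$. Conjugating a translation by an affine map multiplies it by the linear coefficient of that map. We therefore obtain translation by $1$, then by any monomial in the $\lambda_j$, $j\in C$, and finally $\mu\mapsto\mu+G$ for any $G\in R$.

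Exchanging $i_2$ and $i_3$ replaces $\mu$ by $1/\mu$, so we also obtain $1/\mu\mapsto1/\mu+G$. Since $R$ is a product of fields, these two groups of unipotent matrices generate $\SL_2(R)$.
\end{proof}

\begin{rem}\label{cost}
Suppose $r=4$ and $p$ is fixed, and write $\lambda$ for the single coordinate $\lambda_j$. If $G\in\F_p[x]$ has $N$ nonzero terms, the proof realizes $\mu\mapsto\mu+G(\lambda)$ by an explicit sequence of $O(mN)$ moves. Taking each $q$ as small as possible, a move increases $\log_pd$ by at most $m+1$.
\end{rem}

\section{Universality results}\label{s-univ}

We now combine tests and moves to prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $m$ as in \S\ref{s-moves}, large enough that $\Lambda\subseteq S$. We form all vectors $a^C$, including $t$, with $s=p^m$. We normalize $(P_1,P_2,P_r)=(0,1,\infty)$, so that $P\in S$ means that $P_i\in\F$ for $i\leq n$. The construction has four steps.

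{\it Step 1: confining $P$ to $S$.} Let $e^0=(p^m-1,1,\dots,1,p^m-1)$. The polynomials of this type are $\alpha x^{p^m-1}+\beta$ with $\alpha\neq0$. So $\eps_1\in Z(e^0,P)$ if and only if $P_i^{p^m-1}=1$ for $2\leq i\leq n$, that is, if and only if $P\in S$. By Corollary \ref{test}, the polynomial type $e^1=e^0+p^m[t]$ satisfies
\begin{equation}\label{step1}
Z(e^1,P)=U(P)\ \text{ for }P\in S,\qquad Z(e^1,P)=\emptyset\ \text{ for }P\notin S.
\end{equation}

{\it Step 2: encoding $\Lambda$.} Take $I=(1,2,r)$ and $C=\{3,\dots,n\}$, and put $W=\prod_{j\in C}(x-P_j)$, of degree $n-2$. Let $P\in S$. If a map of type $e^1$ has branch points in $Y_I$, we can normalize them as $(Q_1,Q_2,0,\dots,0,\infty)$ with $Q_1Q_2\neq0$. For such configurations $\mu=Q_2/(Q_2-Q_1)$ ranges over $\P^1\smallsetminus\{0,1\}$. They lie in $U(P)$ unless $Q_1/Q_2=W(P_1)/W(P_2)$.

Thus $Z_I(e^1,P)$ is the complement of three points of $\P^1(\F_p(P))$, and its formation commutes with Frobenius. The field $\F_p(P)$ contains $P_1,P_2,P_3$, so $\P^1(\F_p(P))$ has at least four points. Choosing a value on one point of each Frobenius orbit, we obtain $\nu\in\P^1(R)$ such that, for $P\in S$,
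$$\nu(P)\in Z_I(e^1,P)\iff P\in\Lambda.$$

Next, put $c=a^C$ and
$$y(P)=N_c(P)\,(P_1^{n-2},\dots,P_n^{n-2}).$$
In Lemma \ref{eval} we have $L=x^{n-2}-W$, so
$$y(P)\equiv\left(\frac{W(P_1)}{\Pi_c(P_1)},\frac{W(P_2)}{\Pi_c(P_2)},0,\dots,0\right)\pmod{k\one}.$$
Hence $(y(P),\infty)$ lies in $Y_I$, and its $\mu$-coordinate defines a point $\nu'\in\P^1(R)$. Choose $\gamma\in\SL_2(R)$ with $\gamma\nu=\nu'$. Proposition \ref{steer} gives a type $e^2$ which has no maps with $P\notin S$, and such that for $P\in S$,
\begin{equation}\label{step2}
y(P)\in Z(e^2,P)\iff P\in\Lambda.
\end{equation}

{\it Step 3: testing $y(P)$.} Put $b=p^m-1-(n-2)>0$ and
$$e'=e^2+q_1[c]+q_2[b\eps_1],\qquad e^3=e'+q_3[t].$$
Here each $q_j$ is a power of $p^m$ exceeding the degree of the type constructed before it. For $P\in S$ we have $P^{q_j}=P$, and \eqref{scale} gives
$$N_{b\eps_1}(P)\eps_1\equiv-(P_1^{n-2},\dots,P_n^{n-2})\pmod{k\one}.$$
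By two applications of Lemma \ref{digit}, $\eps_1\in Z(e',P)$ if and only if $y(P)\in Z(e^2,P)$. For $P\notin S$, the same lemma shows that $Z(e',P)$ is empty. By \eqref{step2} and Corollary \ref{test},
$$Z(e^3,P)=U(P)\ \text{ for }P\in\Lambda,\qquad Z(e^3,P)=\emptyset\ \text{ for }P\notin\Lambda.$$

These sets account for all maps of type $e^3$. Indeed, the difference $d-e_r$ is unchanged in passing from $e^2$ to $e^3$, so it is less than $q_1$. On the other hand, each of the first $n$ indices has increased by at least $q_1$, since $b\eps_1+t$ has no zero entry. So $e^3_i+e^3_r$ exceeds the degree of $e^3$, which forces $Q_i\neq Q_r$.

{\it Step 4: separating the branch points.} Starting from $e^3$, apply Corollary \ref{separate} to each pair of indices in turn, and call the result $e$. All its indices are at least $2$, and a) is equivalent to b). Uniqueness is Lemma \ref{unique}. For $P\in\Lambda$ the coefficients of \eqref{hyper} are nonzero elements of $\Fbar$, so the generic configuration $Q$ lies in $U(P)$. This gives the asserted bijection.

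It remains to exclude admissible covers. Suppose we have a tame admissible cover of type $e$ of a singular stable curve. Any such cover can be smoothed over $k[[z]]$ (see \cite{we}, or \cite[\S 2]{b-o}). We apply what we have proved over an algebraic closure of $k((z))$. It follows that on the generic fiber of the source, in the coordinate $x$ with $(P_1,P_2,P_r)=(0,1,\infty)$, the $P_i$ are distinct constants.

The function $x$ reduces to a coordinate on one component $C_0$ of the special fiber. Let $X_0$ be the image of $C_0$, and choose a coordinate on the generic fiber of the base which reduces to a coordinate on $X_0$. Since the special fiber of the base is singular and stable, two of the $Q_i$ have the same reduction in this coordinate.

Write the generic cover as $A/B$, for binary forms of degree $d$ over $k[[z]]$, not both divisible by $z$. The reduction $\bar A/\bar B$ is the separable map $C_0\to X_0$. Suppose that the greatest common divisor of $\bar A$ and $\bar B$ has degree $\delta$, and multiplicity $\delta_i$ at $P_i$. The reduced map has degree $d-\delta$ and index at least $e_i-\delta_i$ at $P_i$. By the Hurwitz formula,
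$$2(d-\delta)-2\geq\sum_i(e_i-\delta_i-1)\geq2d-2-\delta.$$
Hence $\delta=0$, and $\bar A/\bar B$ is a map of type $e$ whose branch points are the reductions of the $Q_i$. Two of these coincide, contradicting b).
\end{proof}

\section{Complexity results: the case of four points}\label{s-hard}

For $r=4$ the construction can be carried out efficiently, and within the class of polynomial types. We take $I=(1,2,3)$ and $P=(0,1,\lambda,\infty)$. Every map of polynomial type has branch points in $Y_I$. The set $U(P)$ consists of the nonconstant $Q$ with $\mu\neq\lambda$, and the vector $\eps_1$ has $\mu=1$.

\begin{prop}\label{effective}
Fix $p$. Suppose we are given $m\geq2$ and polynomials $G_1,\dots,G_l\in\F_p[x]$ of degree less than $p^m$, as lists of their nonzero terms. Put
$$\Lambda=\{\lambda\in\F_{p^m}\smallsetminus\{0,1\}: G_j(\lambda)\neq0\text{ for all }j\}.$$
In time polynomial in $m$, $l$ and the total number of terms, one can compute a polynomial type $e$ of length $4$ such that $Z_I(e,P)$ is $\P^1\smallsetminus\{\lambda\}$ for $\lambda\in\Lambda$, and is empty otherwise. In particular, $h_p(e)=|\Lambda|$.
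\end{prop}

\begin{proof}
For $l=0$, use the type $e^1$ of \eqref{step1}. Given a type for $G_1,\dots,G_{j-1}$, apply Proposition \ref{steer} to the translation by $G_j(\lambda)+1-\lambda$. Moves at the pairs $(i,4)$ preserve polynomial types. Wherever $Z_I$ is nonempty, its missing point is now $1+G_j(\lambda)$.

Next apply Corollary \ref{test}, with $s=p^m$ and with $q$ the least power of $p^m$ exceeding the degree. This discards exactly those $\lambda$ with $G_j(\lambda)=0$, and for the others it restores $Z_I=\P^1\smallsetminus\{\lambda\}$. The time bound follows from Remark \ref{cost}.
\end{proof}

To deduce hardness, we encode Boolean formulas by sparse polynomials in one variable, an idea which goes back to Plaisted \cite{pl} and, over finite fields, to Kipnis and Shamir \cite{k-s}. We use Weil's bound \cite[Thm.\ 5.38]{l-n}: if $g\in\F[x]$ has degree $D$ prime to $p$ and $\psi$ is a nontrivial additive character of $\F=\F_{p^m}$, then $|\sum_{\lambda\in\F}\psi(g(\lambda))|\leq(D-1)p^{m/2}$.

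\begin{proof}[Proof of Theorem \ref{hard}]
A polynomial type $(e_1,e_2,e_3,d)$ occurs if and only if $(e_1,e_2,e_3,1,\dots,1,d)$ does, so we may assume $r=4$. (In (ii), the indices $1$ can then be made larger by moves at the pairs $(j,r)$, which do not affect whether a polynomial type occurs.)

We first prove (ii) and (iii). Consider a 3-SAT formula in $v$ variables, with $N$ satisfying assignments. Put $m=6v+6$, and define
$$\tau_j(\lambda)=\Tr_{\F/\F_p}(\lambda^{jp+1})\qquad(1\leq j\leq v).$$
Each $\tau_j$ is given by a polynomial over $\F_p$ with at most $m$ terms. Every nonzero $\F_p$-linear combination of the $x^{jp+1}$ has degree prime to $p$ and at most $vp+1$. By Weil's bound and orthogonality of characters, every fiber of $(\tau_1,\dots,\tau_v):\F\to\F_p^v$ has cardinality within $vp^{1+m/2}$ of $p^{m-v}$.

We now list the polynomials $G$. First take $\tau_j-\alpha$ for all $j$ and all $\alpha\in\F_p\smallsetminus\{0,1\}$. Their nonvanishing forces $\tau_j\in\{0,1\}$. Then for each clause take
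$$1-(1-\ell_1)(1-\ell_2)(1-\ell_3),$$
where its literals $\ell_i$ are represented by $\tau_j$ or $1-\tau_j$. Each of these polynomials has $O(m^3)$ terms, and exponents may be reduced modulo $p^m-1$. They are all nonzero at $\lambda\in\F^*$ exactly when $(\tau_j(\lambda))_j$ is a satisfying assignment.

Let $e$ be the type given by Proposition \ref{effective}. If $N=0$, then $h_p(e)=0$. In any case,
$$|h_p(e)-Np^{m-v}|\leq2^vvp^{1+m/2}+2\leq vp^{4v+4}+2<\tfrac12p^{m-v}.$$
So $e$ occurs if and only if the formula is satisfiable, and $N$ is the integer nearest to $h_p(e)/p^{m-v}$. This proves (ii) and (iii).

For (i), write $E(a)=(a_1+1,a_2+1,a_3+1,|a|+1)$, and use the test vector $t=(0,1,p-1)$ for $s=p$. For $m\geq2$, put
$$a^{(m)}=(p^m-2)\eps_1+p^mt.$$
Its base-$p$ expansion is a word $w_m$ of length $m+1$, which we read starting from the least significant digit. We claim that for $m,l\geq2$,
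\begin{equation}\label{divide}
E(a^{(m)}+p^{m+1}a^{(l)})\text{ occurs}\iff m\nmid l.
\end{equation}

Put $q=p^{m+1}$. As in Step 1 of \S\ref{s-univ}, maps of type $E(a^{(m)})$ exist exactly for $\lambda\in\F_{p^m}\smallsetminus\{0,1\}$ and $\mu\neq\lambda^q$. The type in \eqref{divide} is
$$E(a^{(m)})+q[(p^l-2)\eps_1]+qp^l[t].$$
By Corollary \ref{test}, Lemma \ref{digit} and \eqref{scale}, it occurs if and only if $\lambda^{-q(p^l-2)}\neq\lambda^q$ for some such $\lambda$. This says that $\F_{p^m}\not\subseteq\F_{p^l}$, which proves the claim.

Automatic sets are closed under operations definable using addition \cite{bhmv}. So if (i) failed, some finite automaton would recognize the $a$ for which $E(a)$ is a type that occurs. Two words $w_m$ and $w_{m'}$ with $m<m'$ would lead to the same state. But by \eqref{divide}, the automaton must reject $w_mw_m$ and accept $w_{m'}w_m$.
\end{proof}

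\section{Two examples}\label{s-example}

Our first example writes out the covers produced by a single test. The second proves Theorem \ref{ss}.

\begin{ex}
Let $q=p^m\geq3$, and consider the polynomial type
$$e=\bigl(q-1,\ q+1,\ (p-1)q+1,\ (p+1)q-1\bigr).$$
It is obtained from $(q-1,1,1,q-1)$ by adding $q[t]$ with $t=(0,1,p-1)$. Following the proof of Lemma \ref{digit}, we find that its maps are, up to automorphisms of source and target,
$$f=(x-1)^q(x-\lambda)^{(p-1)q}(x^{q-1}-1)+\beta x^{pq},\qquad\lambda\in\F_q\smallsetminus\{0,1\},\ \beta\in k.$$
The ramification indices at $0,1,\lambda,\infty$ can be read off directly. As $\beta$ varies, the branch points move and the ramification points do not. There are $q-2$ such families, and each contributes one cover of the generic line.
\end{ex}

\begin{ex}\label{ex-ss}
Let $p\geq5$ and $v=(p-1)/2$. The type of Theorem \ref{ss} is
$$e=e^0+p[(v,v,v)],\qquad e^0=(p-2,3,2,p+1).$$
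Take $P=(0,1,\lambda)$. A polynomial of type $e^0$ has derivative proportional to
$$x^{p-3}(x-1)^2(x-\lambda)=x^p-(\lambda+2)x^{p-1}+\cdots.$$
This has a primitive $g_0$ exactly when $\lambda=-2$. By Lemma \ref{digit}, we need only consider this value, for which $P^p=P$.

Since $e^0_1,e^0_2,e^0_3<p$, the polynomials of type $e^0$ are the $\gamma g_0+\beta x^p+\alpha$ with $\gamma\neq0$. Allowing also $\gamma=0$, we obtain a three-dimensional space on which evaluation at $P$ is injective: a member vanishing at $P$ has at least $p+3$ zeros and degree at most $p+1$. It follows that $Z(e^0,P)$ is the complement of the span of $\one$ and $P$.

By Lemma \ref{digit}, $Q\in Z(e,P)$ if and only if, for $a=(v,v,v)$, the quotient $h$ of Notation \ref{notn} has degree $2$. Equivalently, the coefficient of $x^{3v+2}$ in $H$ is nonzero. Put $W=x(x-1)(x+2)$. By the residue theorem, this coefficient is
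$$\sum_j\Res_{P_j}\frac{H\,dx}{W^{v+1}}=\sum_jQ_j\Res_{P_j}\frac{W^v\,dx}{W^p}.$$

Let $\eta$ be the coefficient of $x^{p-1}$ in $W^v$. We have $\deg W^v<2p-1$, and $\binom{i}{p-1}\equiv0\pmod p$ for $p\leq i\leq2p-2$. So $\eta$ is also the coefficient of $(x-P_j)^{p-1}$ in the expansion of $W^v$ at $P_j$. The sum above is therefore
$$\eta\sum_j\frac{Q_j}{W'(P_j)^p}.$$
Hence $h_p(e)=1$ if $\eta\neq0$, and $e$ does not occur if $\eta=0$.

Now $\eta$ is the Hasse invariant of $y^2=W(x)$, and it vanishes exactly when this curve is supersingular \cite[Thm.\ V.4.1]{si}. The curve has $j$-invariant $21952/9$, which is not an integer, so it has no complex multiplication. Its supersingular primes are infinite in number by Elkies \cite{el}, and have density $0$ by Serre \cite{se}. This proves Theorem \ref{ss}.
\end{ex}

For instance, the curve has $24$ points over $\F_{23}$, so the type $(274,256,255,783)$ does not occur in characteristic $23$.

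\section{Further results and discussion}\label{s-discuss}

So far we have prescribed the ramification points of covers of the generic line. The same operations also prescribe the special branch points over which a cover fails to exist. The examples of \cite[\S 6]{os2} have a single exceptional value, and in fact every possible finite set of exceptions arises.

\begin{prop}
Let $B\subseteq\Fbar\smallsetminus\{0,1\}$ be finite and stable under Frobenius. There is a type $e$ of length $4$ such that, for $\mu\in k\smallsetminus\{0,1\}$, a cover of type $e$ with branch points $(0,1,\mu,\infty)$ exists if and only if $\mu\notin B$.
\end{prop}

\begin{proof}
Choose $m\geq2$ with $B\subseteq\F$, and let $\Lambda$ be the Frobenius orbit of a generator $\lambda_0$ of $\F$ over $\F_p$. Apply Proposition \ref{effective} to the polynomial $\prod_{\alpha\in\F\smallsetminus\Lambda}(x-\alpha)$, and then translate by $-\lambda$ using Proposition \ref{steer}. We obtain a type which has maps only for $\lambda\in\Lambda$, and for these $Z_I=\P^1\smallsetminus\{0\}$.

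For each $b\in B$ in turn, choose $G_b\in\F_p[x]$ with $G_b(\lambda_0)=b$. Translate by $-G_b(\lambda)$, apply Corollary \ref{separate} to the pair $(1,3)$, and translate back. Within $Y_I$, the condition $Q_1=Q_3$ means $\mu=0$, so this removes exactly the point $G_b(\lambda)$ from $Z_I$. For each $\lambda\in\Lambda$, the points $G_b(\lambda)$ run through $B$. We end with $Z_I=\P^1\smallsetminus(B\cup\{0\})$.
\end{proof}

Next, the hardness in Theorem \ref{hard} is caused by the fourth ramification point, and does not need a fourth branch point. A type constructed in Proposition \ref{effective} occurs if and only if it has a map with $\mu=1$, that is, with $Q_2=Q_3$. We conclude:

\begin{cor}
For fixed $p$, it is NP-hard to decide whether there is a tame polynomial with three critical points of given ramification indices, the last two of which have the same critical value.
\end{cor}

Our results also translate into statements about monodromy. By \cite{l-o}, the Hurwitz factorizations of a given type form a single pure braid orbit. As in the proof of \cite[Thm.\ 1.4]{os2}, it follows that such a factorization is the monodromy of a cover of the generic line, around some local generating system, exactly when its type occurs. Any extension of the group-theoretic notion of $p$-admissibility in \cite{os2} to all types must therefore reproduce the behavior in Theorems \ref{hard} and \ref{ss}.

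\begin{rem}
All of our constructions rely on families of maps whose branch points move while the ramification points stay fixed, and on the existence of a function with a single prescribed zero and pole. They say nothing about covers of positive genus. We do not know whether there is any obstruction to existence in that case beyond the classical ones.
\end{rem}

\end{document}
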